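\documentclass[12pt,a4paper]{article}

\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{introthm}{Theorem}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Nr}{Nr}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\Kl}{Kl}
\newcommand{\cInd}{\operatorname{c-Ind}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\sT}{\mathsf{T}}
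\newcommand{\sZ}{\mathsf{Z}}
\newcommand{\uK}{\breve{K}}
\newcommand{\uG}{\breve{G}}
\newcommand{\ad}{\mathrm{ad}}
\newcommand{\iGL}{\mathit{GL}}

\begin{document}
\title{Local Jacquet-Langlands correspondences\\
for simple supercuspidal representations\\
of reductive groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine the transfer of simple supercuspidal representations between the inner forms of an arbitrary connected reductive group over a non-archimedean local field. No condition is imposed on the characteristic, on the residue characteristic or on the ramification of the group. In particular, the sum of the characters in an adjoint orbit of simple supercuspidal representations is always stable.
\end{abstract}

\section*{Introduction}
Let $G$ be a connected reductive group over a non-archimedean local field $K$ of residue characteristic $p$, and let $G'$ be an inner form of $G$. One expects a local Jacquet-Langlands correspondence (LJLC), which matches packets of essentially square-integrable representations of $G(K)$ with those of $G'(K)$ so that the sums of their characters agree up to sign. For the inner forms of $\iGL_n$, it is established in \cite{DKV} and \cite{Ba}, and Imai-Tsushima \cite[Theorem 3.5]{IT} determine it on the simple supercuspidal representations for every $K$. For the same groups, later descriptions are found in \cite{BHwild} for totally ramified representations when $p$ is odd, and in \cite{Do}, building on \cite{SS}, for all essentially square-integrable representations up to unramified twist.

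Simple supercuspidal representations make sense for any $G$ (cf.~\cite{GR}, \cite{RY}), but the known results on their packets carry restrictions. For tamely ramified groups, packets are constructed in \cite{KaSW} and \cite{KaEp} when $p$ is prime to the relevant Coxeter number, and the character relations are proved in \cite{KaEp} and \cite{FKS} when $K$ has characteristic zero and $p$ is large. For quasi-split classical groups in characteristic zero, the packets are determined through the endoscopic classification, in \cite{Oi} for odd $p$, and in \cite{HO} and \cite{AHKO} for split groups and $p=2$. The group $\mathit{GSp}_{2n}$ and its inner form are studied in \cite{Ma}. For split adjoint groups, the packets are shown to be singletons in \cite{Ro} under an assumption on base change. As far as we know, neither stability nor transfer is in the literature for a general group and small $p$, for instance for $E_8$ with $p \leq 5$ or for the two forms of $E_7$ with $p \leq 3$.

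In this paper, we extend the theorem of Imai-Tsushima to all connected reductive groups over all $K$. We define a set of parameters $\eta$, which is common to all the inner forms of $G$, and we divide the simple supercuspidal representations of $G(K)$ into explicit finite sets $\Pi_{\eta}(G)$. Each $\Pi_{\eta}(G)$ is one orbit under $G_{\ad}(K)$. Our result is the following, where $\rk$ denotes the $K$-rank.

\begin{introthm}[Theorem \ref{mainthm}]
For any parameter $\eta$ and any corresponding strongly regular semisimple elements $\gamma \in G(K)$ and $\gamma' \in G'(K)$, we have
\[
 (-1)^{\rk G} \sum_{\pi \in \Pi_{\eta}(G)} \tr \pi (\gamma)
 =(-1)^{\rk G'} \sum_{\pi' \in \Pi_{\eta}(G')} \tr \pi' (\gamma').
\]
\end{introthm}

The case $G'=G$ says that the packets are stable. The sign $(-1)^{m-1}$, which enters the inducing character for $\iGL_m(D)$ in \cite{IT}, is replaced in general by the sign of a permutation of the relative affine Dynkin diagram. We do not compute Langlands parameters, and we do not treat the other epipelagic representations of \cite{RY}.

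In \cite{IT}, the LJLC is known to exist, so a few character values suffice to identify it. We have to prove the relation at every element, although we can calculate the characters only at certain generic ones. We show that these carry all but $O(q^{-1})$ of the squared elliptic norm, where $q$ is the cardinality of the residue field. A theorem of Hansen-Kaletha-Weinstein \cite{HKW} implies that a certain elliptic pairing is an integer, and this turns the approximate relation into an exact one for large $q$. We then reach every $q$ by varying an unramified extension of $K$. The use of \cite{HKW} to prove stability is due to Fu \cite{Fu}, who credits Scholze with the idea (cf.~\cite{KV}). There one starts from an elliptic Fargues-Scholze parameter, and the resulting stable combination is not explicit. We need no information on Fargues-Scholze parameters.

In Section \ref{Packet}, we define the parameters and the packets. In Section \ref{Char}, we express the characters at generic elements by Kloosterman sums, and bound the contribution of the other elements. In Section \ref{Transfer}, we state the main theorem and prove it in characteristic zero. In Section \ref{Equal}, we deduce it in characteristic $p$ by using close fields. In Section \ref{Minimal}, we show that no smaller set of representations inside a packet is stable.

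\section*{Notation}
Let $k$ be the residue field of $K$, and put $q=|k|$. We fix a non-trivial character $\psi \colon k \to \bC^{\times}$. Let $K_l$ be the unramified extension of $K$ of degree $l$, with residue field $k_l$. Let $\uK$ be the completion of $K^{\mathrm{ur}}=\bigcup_l K_l$, with residue field $\bar{k}$ and Frobenius automorphism $\sigma$. We write $Z$ for the center of $G$, and put $\uG=G(\uK)$ and $\uG_{\ad}=G_{\ad}(\uK)$. A semisimple element is strongly regular if its centralizer is a maximal torus $T$, and elliptic if moreover $T_{\ad}=T/Z$ is anisotropic. For a permutation $s$ of a set $Y$, we write $Y^s$ for the set of fixed points and $Y/s$ for the set of orbits.

An inner form $G'$ always comes with an inner twisting. By Steinberg's theorem, torsors under connected reductive groups over $K^{\mathrm{ur}}$ or $\uK$ are trivial. Hence we can identify $G'$ with $G$ over some $K_l$, and the Frobenius of $G'$ becomes $\sigma'=\Ad (b) \circ \sigma$ with $b \in \uG_{\ad}$. The identification over $\uK$ is unique up to $\uG_{\ad}$.

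\section{Simple supercuspidal packet}\label{Packet}
In this section, we attach a finite set of supercuspidal representations to a datum shared by all the inner forms of $G$. The construction of the representations follows \cite{GR} and \cite{RY}. We refer to \cite{BT}, \cite{Ti} and \cite{KP} for Bruhat-Tits theory.

Let $\cB$ be the reduced building of $G$ over $\uK$. Let $\kappa \colon \uG \to \Omega$ be the Kottwitz homomorphism, where $\Omega$ is the group of inertia coinvariants of $\pi_1(G)$. It is surjective on $T(\uK)$ for every maximal $\uK$-torus $T$ (cf.~\cite[\S 7]{Ko2}). For an alcove $C$ of $\cB$, let $N_C \subset \uG$ be its stabilizer, $I_C=N_C \cap \Ker \kappa$ the Iwahori subgroup, and $I_C^+$ the pro-unipotent radical of $I_C$. We put $\sT_C=I_C/I_C^+$. We add the subscript $\ad$ for the same objects attached to $G_{\ad}$.

Using $\Ker \kappa$, we identify the sets of faces of codimension one of all the alcoves with one set $\Delta=\coprod_{j \in J} \Delta_j$, where $J$ indexes the $\uK$-simple factors of $G_{\ad}$. Both $\sigma$ and $\uG_{\ad}$ act on $\Delta$, and $\uG_{\ad}$ preserves each $\Delta_j$. There are $\sigma$-stable alcoves, and $G(K) \cap \Ker \kappa$ is transitive on them. We have
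\begin{equation}\label{rank}
 \rk G-\rk G'=|\Delta/\sigma|-|\Delta/\sigma'|.
\end{equation}
For $g \in G(K)$, let $\varepsilon_G(g)$ be the sign of the permutation of $\Delta/\sigma$ given by $g$.

Let $S$ be a maximal $\uK$-split torus whose apartment contains $C$. The affine root system of $S$ is reduced, because $\bar{k}$ is algebraically closed. We identify $\Delta$ with the set of simple affine roots for $C$. Their gradients $a_{\alpha}$ generate the root lattice of $S$. The relations among them are generated by $\sum_{\alpha \in \Delta_j} n_{\alpha} a_{\alpha}=0$ for $j \in J$, where the $n_{\alpha}$ are positive integers. The function $\alpha \mapsto n_{\alpha}$ is invariant under $\sigma$ and $\uG_{\ad}$. We put
\[
 h=\sum_{\alpha \in \Delta} n_{\alpha}.
\]
Let $o_C \in C$ be the point where, for each $j$, all $\alpha \in \Delta_j$ take a common value $r_j$. The numbers $r_j>0$ do not depend on $C$.

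For $\alpha \in \Delta$, let $V_{\alpha}$ be the quotient of $I_C^+$ by the pro-unipotent radical of the parahoric subgroup of the face $\alpha$. It is a line over $\bar{k}$, on which $\sT_C=X_*(S) \otimes \bar{k}^{\times}$ acts by $a_{\alpha}$. We put $V_C=\bigoplus_{\alpha} V_{\alpha}$, and write $I_C^{++}$ for the kernel of the surjection $I_C^+ \to V_C$. The space $V_C$ is the same for $G$ and $G_{\ad}$. The image of $\sT_C$ in $\iGL (V_C)$ is
\begin{equation}\label{image}
 \Bigl\{ (z_{\alpha}) \in (\bar{k}^{\times})^{\Delta} \Bigm|
 \prod_{\alpha \in \Delta_j} z_{\alpha}^{n_{\alpha}}=1 \ \textrm{for all $j \in J$} \Bigr\}.
\end{equation}
Let $\sZ_C \subset \sT_C$ be the kernel of this action. The Teichm\"{u}ller lifts to $S(\uK)$ of its elements are killed by all the roots, so they are central.

Let $E_{\alpha}$ be the set of alcoves other than $C$ which share the face $\alpha$ with $C$. It is a torsor under $V_{\alpha}$. Thus $E_C=\prod_{\alpha} E_{\alpha}$ is an affine space under $V_C$. The group $N_C$ acts on it by affine maps, and $I_C^+$ acts by translations.

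\begin{definition}
We say that $g \in \uG$ is affine generic if it stabilizes an alcove $C$ such that, for every $g$-orbit $O \subset \Delta$ and $\alpha \in O$, the element $g^{|O|}$ has no fixed point in $E_{\alpha}$.
\end{definition}

For example, an element of $I_C^+$ with non-zero image in every $V_{\alpha}$ is affine generic.

\begin{lemma}\label{unique}
An affine generic element stabilizes only one alcove.
\end{lemma}
\begin{proof}
Let $g$ and $C$ be as in the definition. Suppose that $g$ stabilizes $C' \neq C$. A minimal gallery from $C$ to $C'$ first crosses some face $\alpha$ of $C$. Among the alcoves having this face, there is a unique one nearest to $C'$. It belongs to $E_{\alpha}$ and is fixed by $g^{|O|}$, where $O$ is the orbit of $\alpha$. This is a contradiction.
\end{proof}

A generic pair is a pair $x=(C,\lambda)$ of an alcove $C$ and a linear form $\lambda$ on $V_C$ which is non-zero on every $V_{\alpha}$. The group $\uG_{\ad}$ acts on the generic pairs, and so does $\sigma$ by $(\sigma \lambda)(\sigma v)=\lambda (v)^q$. Let $H_x \subset \uG$ be the stabilizer of $x$. We put
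\[
 \lambda_x (g)=\lambda (ge-e) \quad \textrm{for $g \in H_x$},
\]
where $e \in E_C$. Since $g$ fixes $\lambda$, this is independent of $e$. Hence $\lambda_x \colon H_x \to \bar{k}$ is a homomorphism, and it is given by $\lambda$ on $I_C^+$. It vanishes on an element stabilizing an apartment which contains $C$, as we see by taking $e$ in that apartment.

For $O \subset \Delta$, let $\lambda_O$ be the linear form equal to $\lambda$ on $V_{\alpha}$ for $\alpha \in O$ and to zero on the other lines. If $O$ is an orbit of $g \in H_x$ and $\alpha \in O$, then $g^{|O|}$ acts trivially on $V_{\alpha}$. So it acts on $E_{\alpha}$ as the translation by some $v_{\alpha}(g) \in V_{\alpha}$. The equality $g^{d}e-e=\sum_{i=0}^{d-1} g^i (ge-e)$ gives
\begin{equation}\label{transl}
 \lambda \bigl( v_{\alpha}(g) \bigr)=\lambda_O (ge-e).
\end{equation}

\begin{lemma}\label{stab}
Let $x=(C,\lambda)$ be a generic pair and $X$ its $\uG$-orbit. Let $X_C \subset X$ be the set of pairs whose alcove is $C$.
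\begin{enumerate}
\item The set $X$ is stable under $\uG_{\ad}$. The group $\sT_C$ is transitive on $X_C$, and $\sT_{C,\ad}$ is simply transitive on it.
\item The group $H_x/I_C^+$ is an extension of $\Omega$ by $\sZ_C$, on which $H_{x,\ad}$ acts trivially. In particular, it is commutative.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $v=(v_{\alpha}) \in V_C$ be given by $\lambda (v_{\alpha})=1$ for all $\alpha$. By density, it has a strongly regular lift $u \in I_C^+$. Let $T$ be the centralizer of $u$. Then $T_{\ad}(\uK)$ stabilizes $C$ by Lemma \ref{unique}. It fixes $v$ and permutes the lines $V_{\alpha}$, so it fixes $\lambda$. The surjectivity of $\kappa$ on tori gives
\[
 N_C=I_C T(\uK), \qquad N_{C,\ad}=I_{C,\ad} T_{\ad}(\uK).
\]
The groups $\sT_C$ and $\sT_{C,\ad}$ have the same image \eqref{image}, and $\sZ_{C,\ad}=1$. This proves the first claim.

We have $(H_x \cap I_C)/I_C^+=\sZ_C$, which is represented by central elements. Hence we get the asserted extension, and
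\[
 H_x=T(\uK) I_C^+, \qquad H_{x,\ad}=T_{\ad}(\uK) I_{C,\ad}^+.
\]
So $T_{\ad}(\uK)$ acts trivially on $H_x/I_C^+$. Let $s \in I_{C,\ad}^+$ and $a \in H_x/I_C^+$. Then $z=s(a)a^{-1}$ lies in $\sZ_C$, and $s^{p^n}(a)a^{-1}=z^{p^n}$. Since $s^{p^n}$ tends to $1$ and $\sZ_C$ has no $p$-torsion, we obtain $z=1$.
\end{proof}

By Lemma \ref{stab}, conjugation by $\uG_{\ad}$ identifies all the groups $H_x/I_C^+$ for $x \in X$ with one commutative group $A_X$. Let $\iota_x \colon H_x \to A_X$ be the projection. If $X$ is $\sigma$-stable, then $\sigma$ acts on $A_X$.

\begin{definition}
A parameter is a pair $\eta=(X,\chi)$ of a $\sigma$-stable $\uG$-orbit $X$ of generic pairs and a character $\chi \colon A_X^{\sigma} \to \bC^{\times}$.
\end{definition}

Lemma \ref{stab} shows that $X$ is $\sigma$-stable if and only if it is $\sigma'$-stable, and that $\sigma$ and $\sigma'$ then agree on $A_X$. Therefore $G$ and $G'$ have the same parameters.

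For $x \in X^{\sigma}$, the group $H_x^{\sigma}$ is open in $G(K)$ and compact modulo center. We define its character $\theta_{x,\eta}$ by
\begin{equation}\label{theta}
 \theta_{x,\eta}(g)=\varepsilon_G (g)\, \chi \bigl( \iota_x (g) \bigr)\, \psi \bigl( \lambda_x (g) \bigr).
\end{equation}
We put $\pi_{x,\eta}=\cInd_{H_x^{\sigma}}^{G(K)} \theta_{x,\eta}$, and write $\Pi_{\eta}(G)$ for the set of isomorphism classes of the $\pi_{x,\eta}$ with $x \in X^{\sigma}$.

\begin{definition}
An irreducible smooth representation of $G(K)$ is called simple supercuspidal if it contains the character $\psi \circ \lambda$ of $(I_C^+)^{\sigma}$ for some $\sigma$-fixed generic pair $(C,\lambda)$.
\end{definition}

\begin{lemma}\label{root}
Let $(C,\lambda)$ be a $\sigma$-fixed generic pair, and $C' \neq C$ a $\sigma$-stable alcove. Then $\psi \circ \lambda$ is non-trivial on $(I_C^+ \cap I_{C'}^{++})^{\sigma}$.
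\end{lemma}
\begin{proof}
We work in an apartment containing $C$ and $C'$. The functions $\sum_{\alpha \in \Delta_j} n_{\alpha} \alpha$ are constant, and $o_{C'} \neq o_C$. Hence some simple affine root $\alpha \in \Delta_j$ for $C$ satisfies $\alpha (o_{C'})>r_j$. It is positive and not simple for $C'$, so its affine root group lies in $I_{C'}^{++}$.

The groups $I_C^+ \cap I_{C'}^{++}$ and $I_C^{++} \cap I_{C'}^{++}$ are products of affine root groups and the pro-unipotent radical of the parahoric subgroup of $Z_G(S)$. So they are connected and pro-unipotent, and their quotient is a non-zero $\sigma$-stable sum $W$ of lines $V_{\beta}$. By Lang's theorem, $(I_C^+ \cap I_{C'}^{++})^{\sigma}$ maps onto $W^{\sigma}$. Since $\lambda (W^{\sigma})=k$, we obtain the claim.
\end{proof}

\begin{proposition}\label{class}
\begin{enumerate}
\item The representations $\pi_{x,\eta}$ are irreducible and supercuspidal, and they are exactly the simple supercuspidal representations. We have $\pi_{x,\eta} \simeq \pi_{x',\eta'}$ if and only if $\eta=\eta'$ and $x' \in G(K)x$.
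\item The set $\Pi_{\eta}(G)$ is non-empty and finite, and $G_{\ad}(K)$ is transitive on $X^{\sigma}$ and on $\Pi_{\eta}(G)$.
\end{enumerate}
\end{proposition}
\begin{proof}
By Lang's theorem, $(I_C^+)^{\sigma} \to V_C^{\sigma}$ and $H_x^{\sigma} \to A_X^{\sigma}$ are surjective. Suppose that $\theta_{x,\eta}$ and $\theta_{x',\eta'}$ agree on $H_x^{\sigma} \cap H_{x'}^{\sigma}$. Then $x$ and $x'$ have the same alcove by Lemma \ref{root}, and the two surjections give $x=x'$ and $\eta=\eta'$. Mackey theory now gives the irreducibility, the supercuspidality and the criterion for isomorphism (cf.~\cite[11.4]{BHbook}). If an irreducible representation $\pi$ contains $\psi \circ \lambda$, then $H_x^{\sigma}$ acts on the finite-dimensional isotypic subspace. After a twist by $(\psi \circ \lambda_x)^{-1}$, this action factors through the commutative group $A_X^{\sigma}$. So $\pi$ contains some $\theta_{x,\eta}$, and $\pi \simeq \pi_{x,\eta}$.

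Let $C$ be a $\sigma$-stable alcove. By Lemma \ref{stab} and Lang's theorem, $X_C^{\sigma}$ is a torsor under the finite quotient $\sT_{C,\ad}^{\sigma}$ of $I_{C,\ad}^{\sigma}$. Every $G(K)$-orbit in $X^{\sigma}$ meets $X_C^{\sigma}$, and \eqref{theta} is equivariant under $G_{\ad}(K)$. This proves the second claim.
\end{proof}

\section{Character at affine generic element}\label{Char}
In this section, we compare characters at the affine generic elements, and show that the other elements contribute little to the elliptic norm.

We fix a parameter $\eta=(X,\chi)$. For an admissible representation $\pi$ of finite length, we regard its character $\tr \pi$ as a locally constant function on the strongly regular elements. We put
\[
 \Theta_{G,\eta}=\sum_{\pi \in \Pi_{\eta}(G)} \tr \pi.
\]

\begin{lemma}\label{Mackey}
Let $o$ be a special vertex of the building of $G$ over $K$, and let $\gamma \in G(K)$ be strongly regular. For all sufficiently large $r$, we have
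\[
 \Theta_{G,\eta}(\gamma)=\sum_{x=(C,\lambda) \in X^{\sigma},\ \gamma x=x,\ d(o_C,o) \leq r} \theta_{x,\eta}(\gamma).
\]
\end{lemma}
\begin{proof}
The direct sum $\rho$ of the members of $\Pi_{\eta}(G)$ has a basis $(\mathbf{e}_x)_{x \in X^{\sigma}}$ such that $g \mathbf{e}_x \in \bC \mathbf{e}_{gx}$ and $H_x^{\sigma}$ acts on $\mathbf{e}_x$ by $\theta_{x,\eta}$. Let $Q$ be the maximal compact subgroup fixing $o$. The mean of $\rho (u \gamma u^{-1})$ over $u \in Q$ has finite rank, and its trace is $\Theta_{G,\eta}(\gamma)$, by \cite{HCsub} (see also Prasad's appendix to \cite{AD} for arbitrary characteristic). We obtain the claim by summing its diagonal entries over a large finite $Q$-stable subset of $X^{\sigma}$.
\end{proof}

\begin{lemma}\label{bounded}
Let $\gamma \in G(K)$ be elliptic, and let $L$ be a finite Galois extension of $K$ splitting its centralizer $T$. There is a bounded subset of $\cB$ containing every alcove which is stable under $\gamma$ and under $\sigma^l$ for some $l$ prime to $[L:K]$.
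\end{lemma}
\begin{proof}
Let $C$ be such an alcove. We embed the building over $K_l$ into the building over $LK_l$ as in \cite[2.6]{Ti}, with metrics and valuations compatible for all $l$. Let $\mathcal{A}$ be the apartment of $T$. It is fixed pointwise by $\gamma$.

We first bound the distance from $o_C$ to $\mathcal{A}$ (cf.~\cite[\S 4]{MS}). We choose a pinning over $L$, which gives an origin of $\mathcal{A}$. We write $o_C=uz$, where $z \in \mathcal{A}$ and $u=\prod_{a>0} u_a (c_a)$ is a product of root elements. Then $u^{-1} \gamma u \gamma^{-1}$ fixes $z$. Its coordinate at $a$ is $(a(\gamma)-1)c_a$ plus an integral combination of monomials $c_{a_1} \cdots c_{a_n}$ with $n \geq 2$ and $a_1+\cdots+a_n=a$. Let $c \geq 0$ bound the valuations of all $a(\gamma)-1$. By induction on the height, we get
\[
 \mathrm{val}(c_a)+a(z) \geq -(2\, \mathrm{ht}(a)-1)c.
\]
Hence $u$ fixes $z+2c\rho^{\vee}$, where $2\rho^{\vee}$ is the sum of the positive coroots. So the distance from $o_C$ to $\mathcal{A}$ is at most $|2c\rho^{\vee}|$.

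The point of $\mathcal{A}$ nearest to $o_C$ is fixed by $\Gal (LK_l/K_l)=\Gal (L/K)$. Since $\gamma$ is elliptic, this group has only one fixed point in $\mathcal{A}$, and that point is independent of $l$.
\end{proof}

In particular, the condition on $d(o_C,o)$ in Lemma \ref{Mackey} can be dropped for elliptic $\gamma$.

Let $\gamma \in G(K)$ be affine generic. We put $\Sigma=\Delta/\gamma$ and $\Sigma_j=\Delta_j/\gamma$. For each $j$, we divide the integers $\sum_{\alpha \in O} n_{\alpha}$ for $O \in \Sigma_j$ by their greatest common divisor, and write $m_O$ for the results. We define
\[
 \mathbf{m} \colon (\bar{k}^{\times})^{\Sigma} \to (\bar{k}^{\times})^{J};\
 (y_O) \mapsto \Bigl( \prod_{O \in \Sigma_j} y_O^{m_O} \Bigr)_{j \in J}.
\]
Its kernel is a torus. We let $\sigma$ act on the source by $(\sigma y)_{\sigma O}=y_O^q$, and similarly on the target. For a $\sigma$-fixed point $c$ of the target, we put
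\[
 \Kl_{\sigma}(c)=(-1)^{|\Sigma/\sigma|} \sum_{\sigma y=y,\ \mathbf{m}(y)=c} \psi \Bigl( \sum_{O \in \Sigma} y_O \Bigr).
\]
The next proposition extends calculations made in \cite[Section 2]{IT} for $\iGL_m(D)$.

\begin{proposition}\label{generic}
Let $\gamma \in \uG$ be strongly regular and affine generic. If $\gamma$ is fixed by both $\sigma$ and $\sigma'$, then
\[
 (-1)^{\rk G} \Theta_{G,\eta}(\gamma)=(-1)^{\rk G'} \Theta_{G',\eta}(\gamma).
\]
\end{proposition}
\begin{proof}
The unique alcove $C$ stabilized by $\gamma$ is stable under $\sigma$ and $\sigma'$. For $\alpha \in O \in \Sigma$, the affine map $\gamma^{|O|}$ of the line $E_{\alpha}$ has no fixed point. So it is the translation by some $v_{\alpha} \neq 0$. The basis $(v_{\alpha})$ of $V_C$ is permuted by $\gamma$, $\sigma$ and $\sigma'$. Hence the coordinates $y_O=\lambda (v_{\alpha})$ identify the $\gamma$-fixed generic pairs $x=(C,\lambda)$ with the points of $(\bar{k}^{\times})^{\Sigma}$, compatibly with $\sigma$ and $\sigma'$. We have $\lambda_x (\gamma)=\sum_O y_O$ by \eqref{transl}.

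By \eqref{image}, the group $\Ker \mathbf{m}$ is contained in $\sT_C/\sZ_C$. So $X_C^{\gamma}$ is a union of fibers of $\mathbf{m}$. If $s \in \sT_C$ lifts an element of $\Ker \mathbf{m}$, then $z(s)=s^{-1} \gamma s \gamma^{-1}$ lies in $\sZ_C$, and $\iota_{sx}(\gamma)=z(s) \iota_x (\gamma)$. The homomorphism $z \colon \Ker \mathbf{m} \to \sZ_C$ is killed by the order of the action of $\gamma$ on $\sT_C$, which is finite. Since $\Ker \mathbf{m}$ is divisible, $z$ is trivial. Therefore $\iota_x (\gamma)$ takes a constant value $a(c)$ on each fiber $\mathbf{m}^{-1}(c) \subset X_C^{\gamma}$.

The permutation $\gamma$ of $\Delta/\sigma$ has $|\Sigma/\sigma|$ cycles, so $\varepsilon_G (\gamma)=(-1)^{|\Delta/\sigma|-|\Sigma/\sigma|}$. By Lemma \ref{Mackey}, we obtain
\begin{equation}\label{Klformula}
 (-1)^{|\Delta/\sigma|} \Theta_{G,\eta}(\gamma)
 =\sum_{c \in \mathbf{m}(X_C^{\gamma})^{\sigma}} \chi \bigl( a(c) \bigr) \Kl_{\sigma}(c).
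\end{equation}
The same formula holds for $G'$ and $\sigma'$, and $\sigma$ agrees with $\sigma'$ on $(\bar{k}^{\times})^J$. By \eqref{rank}, it remains to show $\Kl_{\sigma}=\Kl_{\sigma'}$.

Let $J_0$ be a set of representatives of $J/\sigma$, and $f_j$ the length of the orbit of $j$. The $\sigma$-fixed points $c$ form the group $\prod_{j \in J_0} k_{f_j}^{\times}$. Let $\xi=(\xi_j)$ be a character of this group. Then $\sum_c \xi (c) \Kl_{\sigma}(c)$ is a product over $j \in J_0$ and over the $\sigma^{f_j}$-orbits in $\Sigma_j$. If the orbit of $O$ has length $n$, its factor is
\[
 -\sum_{y \in k_{nf_j}^{\times}} \xi_j^{m_O} (\Nr_{k_{nf_j}/k_{f_j}} y)\, \psi (\Tr_{k_{nf_j}/k} y)
 =\Bigl( -\sum_{y \in k_{f_j}^{\times}} \xi_j^{m_O}(y)\, \psi (\Tr_{k_{f_j}/k} y) \Bigr)^{n}
\]
by the Hasse-Davenport relation. Thus the product has one Gauss sum for each $j \in J_0$ and each $O \in \Sigma_j$, whatever the orbits are. It is therefore the same for $\sigma$ and $\sigma'$, and we conclude by Fourier inversion.
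\end{proof}

In the rest of this section, $K$ has characteristic zero. Let $\phi_1$ and $\phi_2$ be class functions on the elliptic elements which transform under $Z(K)$ by the same unitary character. We put
\[
 \langle \phi_1,\phi_2 \rangle=\sum_T \frac{1}{|N_{G(K)}(T)/T(K)|}
 \int_{T(K)/Z(K)} \delta (\gamma) \phi_1 (\gamma) \overline{\phi_2 (\gamma)}\, d\gamma,
\]
where $T$ runs through the conjugacy classes of elliptic maximal tori, $\delta$ is the absolute value of the Weyl discriminant, and $d\gamma$ has total mass one. If $\pi$ is supercuspidal, and $\pi$ and $\rho$ are irreducible with the same unitary central character, then
\begin{equation}\label{orth}
 \langle \tr \rho,\tr \pi \rangle=
 \begin{cases} 1 & \textrm{if $\rho \simeq \pi$},\\ 0 & \textrm{otherwise}. \end{cases}
\end{equation}
This is the usual orthogonality relation, obtained by evaluating $\tr \rho$ on a matrix coefficient of $\pi^{\vee}$ (cf.~\cite{HCbook}).

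\begin{proposition}\label{estimate}
Assume that $\chi$ is unitary and $\Pi_{\eta}(G)$ has one element. Let $\Theta_{G,\eta}^{\circ}$ be the function equal to zero at the affine generic elements and to $\Theta_{G,\eta}$ elsewhere. Then we have
\[
 \| \Theta_{G,\eta}^{\circ} \|^2 \leq \frac{h^2}{q-1}.
\]
\end{proposition}
\begin{proof}
We fix $x=(C,\lambda) \in X^{\sigma}$. The character of the irreducible representation of $N_C^{\sigma}$ induced from $\theta_{x,\eta}$ is
\[
 \phi (g)=\sum_{x' \in X_C^{\sigma},\ gx'=x'} \theta_{x',\eta}(g).
\]
Let $\gamma \in G(K)$ be strongly regular and affine generic. By Lemma \ref{unique}, it is elliptic, and the elements $g \in G(K)$ with $g^{-1} \gamma g \in N_C$ form one coset of $N_C^{\sigma}$. If $\gamma \in N_C$, we have $\Theta_{G,\eta}(\gamma)=\phi (\gamma)$. By the Weyl integration formula, $\| \Theta_{G,\eta} \|^2-\| \Theta_{G,\eta}^{\circ} \|^2$ is the integral of $|\phi|^2$ over the affine generic part of $N_C^{\sigma}/Z(K)$. Here and below, compact groups have total mass one. Both $\| \Theta_{G,\eta} \|^2$ and $\int |\phi|^2$ equal $1$.

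For $g \in N_C^{\sigma}$, let $r(g)$ be the number of $\alpha \in \Delta$ such that $g^{|O|}$ has a fixed point in $E_{\alpha}$, where $O$ is the $g$-orbit of $\alpha$. This is a class function, and $r(g) \geq 1$ unless $g$ is affine generic. By Frobenius reciprocity, we get
\begin{equation}\label{recip}
 \| \Theta_{G,\eta}^{\circ} \|^2 \leq \int_{N_C^{\sigma}/Z(K)} r |\phi|^2
 =\int_{H_x^{\sigma}/Z(K)} r\, \phi\, \overline{\theta_{x,\eta}}.
\end{equation}
We fix $g_0 \in H_x^{\sigma}$, and take the mean of the last integrand over $g=ug_0$ with $u \in (I_C^+)^{\sigma}$. Let $v \in V_C^{\sigma}$ be the image of $u$. We have
\[
 \phi (g) \overline{\theta_{x,\eta}(g)}=\sum_{\lambda'} c_{\lambda'}\, \psi \bigl( (\lambda'-\lambda)(v) \bigr),
\]
where $(C,\lambda')$ runs through the $g_0$-fixed points of $X_C^{\sigma}$, and the $c_{\lambda'}$ are constants of absolute value one.

Let $\alpha \in \Delta_j$, and let $O$ be its $g_0$-orbit. Let $n$ and $f$ be the numbers of $\sigma$-conjugates of $O$ and $j$ respectively. The map $\lambda_O \colon V_C^{\sigma} \to k_n$ is $k$-linear and surjective. By \eqref{transl}, the set of $v$ for which $\alpha$ is counted in $r(g)$ is empty or a coset of its kernel. So $\alpha$ contributes to the mean at most $q^{-n}$ times the number of $\lambda'$ such that $\lambda'-\lambda$ vanishes on this kernel. Such a $\lambda'$ is obtained from $\lambda$ by multiplying each $\lambda_{\sigma^i O}$ by $z^{q^i}$ for some $z \in k_n^{\times}$. By \eqref{image}, we have
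\[
 \Nr_{k_n/k_f}(z)^{|O| n_{\alpha}}=1.
\]
Since $|O| n_{\alpha} \leq h$, there are at most $h(q^n-1)/(q-1)$ such $z$. Thus each $\alpha$ contributes at most $h/(q-1)$ in absolute value. Since $|\Delta| \leq h$, the right hand side of \eqref{recip} is at most $h^2/(q-1)$.
\end{proof}

\section{Transfer to inner form}\label{Transfer}
In this section, we state the main theorem and prove it in characteristic zero. Two strongly regular elements $\gamma \in G(K)$ and $\gamma' \in G'(K)$ are said to correspond if they are conjugate over an algebraic closure of $K$.

\begin{theorem}\label{mainthm}
Let $G$ be a connected reductive group over a non-archimedean local field $K$, and $G'$ an inner form of $G$. For any parameter $\eta$ and any corresponding strongly regular elements $\gamma \in G(K)$ and $\gamma' \in G'(K)$, we have
\begin{equation}\label{main}
 (-1)^{\rk G} \Theta_{G,\eta}(\gamma)=(-1)^{\rk G'} \Theta_{G',\eta}(\gamma').
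\end{equation}
\end{theorem}

\begin{remark}
Let $G(K)=\iGL_m(D)$ be an inner form of $\iGL_n(K)$ with $n \geq 2$. In \cite{IT}, one takes a uniformizer $\varpi$, a root of unity $\zeta \in \mu_{q-1}(K)$, and a generator $\varphi_{\zeta}$ of the radical of a minimal hereditary order with $\varphi_{\zeta}^n=\zeta \varpi$. The order and the form $1+v \mapsto \mathrm{Trd}(\varphi_{\zeta}^{-1}v)$ give a $\sigma$-fixed generic pair $x$. Over $\uK$, the element $\varphi_{\zeta}$ is conjugate to a monomial matrix independent of $D$. So the orbit $X$ depends only on $\zeta$, and we have $A_X^{\sigma}=k^{\times} \times \varphi_{\zeta}^{\bZ}$ and $\lambda_x (\varphi_{\zeta})=0$. Since $\varphi_{\zeta}$ acts on $\Delta/\sigma$ as an $m$-cycle, we get $\theta_{x,\eta}(\varphi_{\zeta})=(-1)^{m-1} \chi (\varphi_{\zeta})$. Thus \eqref{theta} is the inducing character of \cite{IT}, and Theorem \ref{mainthm} for these groups is \cite[Theorem 3.5]{IT}.
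\end{remark}

Let $T$ be the centralizer of $\gamma$. The elements conjugating $\gamma$ to $\gamma'$ form a $T$-torsor, which has a point over $K^{\mathrm{ur}}$. Changing the identification of $G'$ with $G$, we may therefore assume that
\begin{equation}\label{normal}
 \gamma'=\gamma, \qquad \sigma'=\Ad (t) \circ \sigma \quad \textrm{with $t \in T_{\ad}(K^{\mathrm{ur}})$}.
\end{equation}

\begin{lemma}\label{reduce}
It suffices to prove Theorem \ref{mainthm} when $Z$ is an induced torus and $\chi$ is unitary.
\end{lemma}
\begin{proof}
We embed $Z$ in an induced torus $\tilde{Z}$, and put $\tilde{G}=(G \times \tilde{Z})/Z$. This group has center $\tilde{Z}$ and adjoint group $G_{\ad}$. By Lemma \ref{stab}, $X$ is also an orbit of $\tilde{G}(\uK)$. Let $\tilde{A}_X$ be the associated commutative group. The map $A_X \to \tilde{A}_X \times \Omega$ is injective, because $\sZ_C$ is represented by elements of finite order prime to $p$. So $\chi$ extends to a character $(\tilde{\chi},\chi_0)$ of $\tilde{A}_X^{\sigma} \times \Omega^{\sigma}$. By Lemma \ref{Mackey}, we have
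\[
 \Theta_{G,\eta}(\gamma)=\chi_0 \bigl( \kappa (\gamma) \bigr)\, \Theta_{\tilde{G},(X,\tilde{\chi})}(\gamma),
\]
and similarly for $G'$. Hence we can replace $G$ by $\tilde{G}$. Further, $|\chi|$ is trivial on $\sZ_C^{\sigma}$, so it comes from a character of $\Omega$. Replacing $\chi$ by $\chi/|\chi|$ multiplies both sides of \eqref{main} by the same number.
\end{proof}

Until the end of Section \ref{Equal}, we assume that $Z$ is an induced torus and $\chi$ is unitary. Then $G(K) \to G_{\ad}(K)$ is surjective, and $\Pi_{\eta}(G)$ has one element by Proposition \ref{class}. The same holds for every inner form and over every $K_l$.

In the rest of this section, $K$ has characteristic zero. Let $\Gamma$ be its absolute Galois group. We use the following facts from \cite{Ko1}. A basic element $b \in \uG$ defines an inner form $G_b$ with Frobenius $\Ad (b) \circ \sigma$, and the basic $\sigma$-conjugacy classes are classified by $\pi_1(G)_{\Gamma}$. For a torus $T$, the $\sigma$-conjugacy classes in $T(\uK)$ are classified by $X_*(T)_{\Gamma}$. We write $t_{\nu} \in T(\uK)$ for a representative of the class of $\nu \in X_*(T)$. If $T$ is an elliptic maximal torus of $G$, then $t_{\nu}$ is basic.

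Let $\mu$ be a geometric conjugacy class of cocharacters of $G$. Let $d_{\mu}$ be the dimension of the irreducible representation of the dual group with extreme weight $\mu$, and $m_{\mu}(\nu)$ the multiplicity of a weight $\nu$ in it. Let $b$ be a basic element with the same class as $\mu$ in $\pi_1(G)_{\Gamma}$. Let $\gamma \in G(K)$ be elliptic with centralizer $T$. If $\nu \in X_*(T)$ and $m_{\mu}(\nu) \neq 0$, then $t_{\nu}$ is $\sigma$-conjugate to $b$. So $\gamma \in G_{t_{\nu}}(K)$ gives a conjugacy class $\gamma_{\nu}$ in $G_b(K)$. For a class function $\phi$ on the elliptic elements of $G_b(K)$, we put
\[
 (\cH_{\mu} \phi)(\gamma)=\sum_{\nu \in X_*(T)} m_{\mu}(\nu) \phi (\gamma_{\nu}).
\]

\begin{theorem}[{\cite[Definition 3.2.7 and Theorem 6.5.2]{HKW}}]\label{HKWthm}
For any irreducible smooth representation $\rho$ of $G_b(K)$, the function $\cH_{\mu}(\tr \rho)$ is the restriction to the elliptic elements of a finite $\bZ$-linear combination of irreducible characters of $G(K)$.
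\end{theorem}

Up to sign, the combination is the Euler characteristic of the $\rho$-part of the cohomology of a space of local shtukas. This theorem does not assume the local Langlands correspondence.

\begin{lemma}\label{norm}
We have $\| \cH_{\mu} \phi \| \leq d_{\mu} \| \phi \|$.
\end{lemma}
\begin{proof}
Grouping conjugacy classes into stable classes, we have
\[
 \| \phi \|^2=\sum_T \frac{1}{|(N_G(T)/T)(K)|} \int_{T(K)/Z(K)} \delta (\gamma)
 \sum_{\gamma'} |\phi (\gamma')|^2 \, d\gamma,
\]
where $T$ runs through the stable classes of elliptic maximal tori, which are the same for $G$ and $G_b$, and $\gamma'$ runs through the conjugacy classes in $G_b(K)$ corresponding to $\gamma$. The same formula holds for functions on $G(K)$. The classes corresponding to $\gamma$ in $G(K)$ and in $G_b(K)$ are parametrized by the fibers of $X_*(T)_{\Gamma} \to \pi_1(G)_{\Gamma}$ over $0$ and over the class of $\mu$ respectively. In these terms, $\cH_{\mu}$ is a sum of $d_{\mu}$ translations from one fiber to the other. So the triangle inequality gives the claim.
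\end{proof}

\begin{proposition}\label{eigen}
If $q-1>2h^2 d_{\mu}$, then we have
\[
 (-1)^{\rk G_b}\, \cH_{\mu} \Theta_{G_b,\eta}=(-1)^{\rk G} d_{\mu} \Theta_{G,\eta}
\]
on the elliptic elements of $G(K)$.
\end{proposition}
\begin{proof}
We put $\Theta=\Theta_{G,\eta}$ and $\Theta'=(-1)^{\rk G-\rk G_b} \Theta_{G_b,\eta}$. They have the same central character by \eqref{theta}, and both have norm one. We apply Theorem \ref{HKWthm}, discarding the constituents with other central characters, whose total contribution vanishes. By \eqref{orth}, the number $n=\langle \cH_{\mu} \Theta',\Theta \rangle$ is an integer.

Being affine generic is invariant under conjugation by $\uG$. Hence Proposition \ref{generic} gives
\[
 \cH_{\mu} \Theta'-d_{\mu} \Theta=\cH_{\mu} \Theta'^{\circ}-d_{\mu} \Theta^{\circ},
\]
and this function vanishes at the affine generic elements. By Lemma \ref{norm} and Proposition \ref{estimate}, we obtain
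\[
 |n-d_{\mu}|=\bigl| \langle \cH_{\mu} \Theta'^{\circ}-d_{\mu} \Theta^{\circ},\Theta^{\circ} \rangle \bigr|
 \leq \frac{2h^2 d_{\mu}}{q-1}<1.
\]
Therefore $n=d_{\mu}$. Using Lemma \ref{norm} again, we get
\[
 \| \cH_{\mu} \Theta'-d_{\mu} \Theta \|^2 \leq d_{\mu}^2-2nd_{\mu}+d_{\mu}^2=0.
\]
Since the function is locally constant, it is zero.
\end{proof}

\begin{corollary}\label{largeq}
There is a number $q_0$, depending only on $G_{\uK}$, such that \eqref{main} holds at the elliptic elements if $q>q_0$.
\end{corollary}
\begin{proof}
We choose classes $\mu_1,\ldots,\mu_n$ whose members in a maximal torus generate its cocharacter group, and put $q_0=1+2h^2 \max_i d_{\mu_i}$. Let $\gamma$ be elliptic with centralizer $T$. We put
\[
 F(\nu)=(-1)^{\rk G_{t_{\nu}}} \Theta_{G_{t_{\nu}},\eta}(\gamma) \quad \textrm{for $\nu \in X_*(T)$}.
\]
This function factors through the finite group $X_*(T_{\ad})_{\Gamma}$. Applying Proposition \ref{eigen} to $G_{t_{\nu}}$ in place of $G$, we get
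\[
 d_{\mu_i} F(\nu)=\sum_{\nu'} m_{\mu_i}(\nu') F(\nu+\nu').
\]
So the set where the real part of $F$ is maximal is stable under the addition of generators of this finite group. Hence the real part is constant, and so is the imaginary part. The element $t$ in \eqref{normal} lifts to $T(\uK)$, and a lift can be taken as some $t_{\nu}$. Then \eqref{main} is the equality $F(0)=F(\nu)$.
\end{proof}

\begin{proposition}\label{elliptic}
The relation \eqref{main} holds at the elliptic elements for every $q$.
\end{proposition}
\begin{proof}
We assume \eqref{normal}. Let $L$ be as in Lemma \ref{bounded}, and put $M=[L:K] \cdot |\Delta|!$. We consider only the positive integers $l \equiv 1 \bmod M$. For these, $\gamma$ is elliptic over $K_l$, and $\sigma^l$ and $\sigma'^l$ act on $\Delta$ as $\sigma$ and $\sigma'$. For $a \in A_X^{\sigma^l}$, we put
\[
 S_l(a)=(-1)^{|\Delta/\sigma|} \varepsilon_G (\gamma)
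 \sum_{x \in X^{\sigma^l},\ \gamma x=x,\ \iota_x (\gamma)=a} \psi \bigl( \Tr_{k_l/k} \lambda_x (\gamma) \bigr).
\]
We define $S'_l(a)$ in the same way for $G'$. These numbers vanish for all but finitely many $a$. Suppose that $q^l>q_0$. We apply Corollary \ref{largeq} over $K_l$, with the additive character $\psi \circ \Tr_{k_l/k}$. By Lemma \ref{Mackey}, it gives
\[
 \sum_a \chi_l (a) \bigl( S_l(a)-S'_l(a) \bigr)=0
\]
for every unitary character $\chi_l$ of $A_X^{\sigma^l}$. Hence we have $S_l(a)=S'_l(a)$ if $q^l>q_0$. It suffices to show this equality for $l=1$ and $a \in A_X^{\sigma}$.

We fix $x_0=(C_0,\lambda_0) \in X^{\sigma}$ and a lift $g_a \in H_{x_0}^{\sigma}$ of $a$. By Lemma \ref{bounded}, there is an integer $r$, independent of $l$, such that the alcoves occurring in $S_l(a)$ have gallery distance at most $r$ from $C_0$. The alcoves within this distance form a finite union of Schubert varieties in the Witt vector affine flag variety (cf.~\cite[1.4]{Zh}, \cite{BS}). The pairs in $X$ over them form a torsor under the perfection of a torus. So they are the $\bar{k}$-points of the perfection of a $k$-scheme of finite type, with Frobenius $\sigma$. For $x=gx_0$, the conditions $\gamma x=x$ and $\iota_x (\gamma)=a$ mean $g_a^{-1} g^{-1} \gamma g \in I_{C_0}^+$. They define a closed subscheme over $k$, on which
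\[
 \lambda_x (\gamma)=\lambda_{x_0}(g_a)+\lambda_{x_0} (g_a^{-1} g^{-1} \gamma g)
\]
is a regular function defined over $k$. The same is true for $G'$.

By the Grothendieck trace formula for Artin-Schreier sheaves, there are finitely many $c_i \in \bZ$ and $\beta_i \in \bC^{\times}$ such that
\[
 S_{1+nM}(a)-S'_{1+nM}(a)=\sum_i c_i \beta_i (\beta_i^M)^n \quad \textrm{for all $n \geq 0$}.
\]
This sequence satisfies a linear recurrence whose characteristic roots are non-zero, and it vanishes for large $n$. Hence it vanishes for $n=0$.
\end{proof}

To pass to the non-elliptic elements, we use the following result of Arthur.

\begin{theorem}[{\cite[Theorems 6.1 and 6.2]{Ar}, cf.~\cite[XI.3 and XI.4]{MW}}]\label{Arthur}
Let $G^*$ be the quasi-split inner form of $G$. Let $\Theta$ and $\Theta^*$ be finite linear combinations of characters of irreducible square-integrable representations of $G(K)$ and $G^*(K)$ respectively. Assume that, on the elliptic elements, $\Theta^*$ is constant on stable classes, and $\Theta$ and $\Theta^*$ agree at corresponding elements. Then both properties hold on all the strongly regular elements.
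\end{theorem}

\begin{proof}[Proof of Theorem \ref{mainthm} in characteristic zero]
By Proposition \ref{elliptic}, the functions $(-1)^{\rk G} \Theta_{G,\eta}$ and $(-1)^{\rk G^*} \Theta_{G^*,\eta}$ satisfy the assumptions of Theorem \ref{Arthur}. The same holds with $G'$ in place of $G$. Since $G^*$ is quasi-split, some $\gamma^* \in G^*(K)$ corresponds to $\gamma$ and $\gamma'$. Both sides of \eqref{main} are equal to $(-1)^{\rk G^*} \Theta_{G^*,\eta}(\gamma^*)$.
\end{proof}

\section{Equal characteristic case}\label{Equal}
In this section, we prove Theorem \ref{mainthm} for $K=k((\varpi))$. We use the method of close fields of \cite{De} and \cite{Kaz}, which is applied to the LJLC in \cite{Ba}. We put the fields into a continuous family as in \cite{LH}. Lemma \ref{family} is a variant of results in \cite{Ga}.

For $i \geq 1$, let $K^{(i)}$ be the extension of $W(k)[1/p]$ generated by an element $\varpi_i$ with $\varpi_i^i=p$. We put $K^{(\infty)}=K$. Teichm\"{u}ller expansions identify $\coprod_{i \leq \infty} K^{(i)}$ with the locally compact space $\{1,2,\ldots,\infty\} \times K$. The fiberwise field operations are continuous, since $\mathcal{O}_{K^{(i)}}/(\varpi_i^i)=k[\varpi]/(\varpi^i)$. Let $R$ be the ring of germs at $\infty$ of continuous sections. It is a local ring with residue field $K$, and it is henselian by Newton's method. We put $R_l=R \otimes_{W(k)} W(k_l)$. In the following, a statement involving $i$ is meant for all sufficiently large $i \leq \infty$.

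A smooth affine $R$-scheme $\mathcal{Y}$ gives $K^{(i)}$-schemes $Y^{(i)}$ and a locally compact totally disconnected space $\mathbf{Y}=\coprod_i Y^{(i)}(K^{(i)})$. Since $R$ is henselian, every point over $\infty$ extends to a section, and smooth morphisms induce open maps. We often use the following consequence of compactness:
\begin{itemize}
\item[$(*)$] If $\mathbf{U} \subset \mathbf{Y}$ is compact, $\mathbf{U}' \subset \mathbf{Y}$ is open and $U^{(\infty)} \subset U'^{(\infty)}$, then $U^{(i)} \subset U'^{(i)}$.
\end{itemize}

We assume \eqref{normal}, and fix $x=(C,\lambda) \in X^{\sigma}$. We take $l$ such that $\sigma'^l=\sigma^l$, and such that a maximal $\uK$-split torus $S$ whose apartment contains $C$ is defined and split over $K_l$. We lift $G$ to a reductive group $\cG$ over $R$ by \cite[XXIV, 1.21]{SGA3}. The center of $\cG$ is again an induced torus. By smoothness, $T$ lifts to a maximal torus $\cT$ of $\cG$. The element $t$ lies in the kernel of the norm $T_{\ad}(K_l) \to T_{\ad}(K)$. This kernel is given by a torus, so $t$ lifts to an element of $\cT_{\ad}(R_l)$ of norm one. Twisting $\cG$ by it, we get a lift $\cG'$ of $G'$ which also contains $\cT$.

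We put $\mathbf{G}_l=\coprod_i G^{(i)}(K_l^{(i)})$. For $m \geq 1$, let $I_C(m)$ be the Moy-Prasad subgroup of level $m$ at $o_C$.

\begin{lemma}\label{family}
The affine root systems of the $G^{(i)}$ can be identified, and there are $\sigma$-stable alcoves $C^{(i)}$ with $C^{(\infty)}=C$, in such a way that the following hold.
\begin{enumerate}
\item The $K_l^{(i)}$-points of each of $I_{C^{(i)}}$, $I_{C^{(i)}}^+$, $I_{C^{(i)}}^{++}$ and $I_{C^{(i)}}(m)$ form a compact open subset of $\mathbf{G}_l$. Those of $N_{C^{(i)}}$ form an open and closed subset $\mathbf{N}_l$.
\item There is a locally constant map $\mathbf{N}_l \to (N_C/I_C^{++})^{\sigma^l}$, extending the projection at $\infty$, which induces $\sigma$-equivariant isomorphisms
\[
 (N_{C^{(i)}}/I_{C^{(i)}}^{++})^{\sigma^l} \simeq (N_C/I_C^{++})^{\sigma^l}.
\]
They respect the actions on $\Delta$, the $k_l$-lines $V_{\alpha}^{\sigma^l}$, and the images of the stabilizers of the chosen apartments.
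\end{enumerate}
\end{lemma}
\begin{proof}
The group $G$ is quasi-split over $K_l$. The torus $T_0=Z_G(S)$ is an extension of the induced torus $T_{0,\ad}$ by the induced torus $Z$. Such an extension splits, so $T_0$ is induced. Hence a Chevalley-Steinberg system gives coordinates on $T_0$ and on the root groups, with values in finitely many totally ramified separable extensions $L$ of $K_l$ (cf.~\cite[4.1]{BT}). Isomorphisms of reductive groups lift over $R_l$, so $\cG_{R_l}$ is the quasi-split group with the same based root datum and Galois action, and these coordinates lift. Each $L$ lifts by lifting an Eisenstein polynomial. This gives totally ramified extensions $L^{(i)}$ with uniformizers. In $\coprod_i L^{(i)}$, the balls are compact and open, and the valuation and the leading coefficient are locally constant away from zero.

The valuation of the root datum is given by the valuations of the coordinates. The set of affine roots depends only on the ramification indices and, for multipliable roots, on the differents of the quadratic extensions involved (cf.~\cite[4.2 and 4.3]{BT}). So it is independent of $i$, and $C$ defines $C^{(i)}$. Each of the four groups in the first claim is a product, inside the big cell, of filtration subgroups of $T_0$ and of the root groups. Hence it gives a compact open subset of $\mathbf{G}_l$. Let $\mathbf{I}_l$ be the one given by the Iwahori subgroups. By $(*)$, it is $\sigma$-stable, and so is $C^{(i)}$.

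The Iwahori-Weyl group is independent of $i$. Its elements $w$ are represented by sections $\dot{w}$, which are products of monomials in the uniformizers and the standard Weyl representatives. By the Bruhat decomposition, $\mathbf{G}_l$ is the disjoint union of the compact open sets $\mathbf{I}_l \dot{w} \mathbf{I}_l$. The union of those with $w$ of length zero is $\mathbf{N}_l$. This proves the first claim.

The group $(N_C/I_C^{++})^{\sigma^l}$ is an extension of $\Omega$ by a finite group, so it is finitely presented. As generators, we take the elements of the $V_{\alpha}^{\sigma^l}$, the Teichm\"{u}ller lifts of the elements of $\sT_C^{\sigma^l}$, and finitely many $\dot{w}$. The coordinates extend them to sections, where the leading coefficients identify the lines $V_{\alpha}^{\sigma^l}$ for all $i$. Each defining relation, and each formula for the image of a generator under $\sigma$, says that a certain section lies in $I_C^{++}$ at $\infty$. By openness, it holds at $i$. We thus get a $\sigma$-equivariant homomorphism from the group at $\infty$ to the group at $i$. It is bijective on the subquotients $V_C^{\sigma^l}$, $\sT_C^{\sigma^l}$ and $\Omega$. The inverses of these homomorphisms give the required map.
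\end{proof}

By Lemma \ref{family}, the form $\lambda$ gives $\sigma$-fixed generic pairs $x^{(i)}$. Let $X^{(i)}$ be the orbit of $x^{(i)}$. We have $\sigma$-equivariant isomorphisms $A_{X^{(i)}}^{\sigma^l} \simeq A_X^{\sigma^l}$, so $\chi$ gives parameters $\eta^{(i)}$. The $K_l^{(i)}$-points of the $H_{x^{(i)}}$ form an open and closed subset $\mathbf{H}_l$ of $\mathbf{G}_l$, on which the maps $\iota_{x^{(i)}}$ are locally constant. So are the maps $\lambda_{x^{(i)}}$, since they extend $\lambda$ and vanish on the stabilizer of the apartment. Therefore the extensions by zero of the $\theta_{x^{(i)},\eta^{(i)}}$ form a locally constant function $\dot{\theta}$ on $\mathbf{G}$.

The same parameters serve for $\cG'$. Indeed, by Proposition \ref{class} over $K_l$, there is $g \in G(K_l)$ with $gx \in X^{\sigma'}$. We lift $g$ to $\cG (R_l)$, and then lift $g^{-1} t \sigma (g)$ from $\cG_{\ad}(R_l)$ to $\cG (R_l)$. The resulting section lies in $\mathbf{H}_l$ at $\infty$, and hence at $i$. So $g^{(i)}x^{(i)}$ is fixed by $\sigma'$, and the action of $\sigma'$ on $\Delta$ is independent of $i$. Conjugating by $g$, we obtain for $\cG'$ all the statements made for $\cG$. In particular, the next lemma holds for both groups.

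\begin{lemma}\label{trace}
Let $\mathbf{U} \subset \mathbf{G}$ be compact and open with $U^{(\infty)} \neq \emptyset$. Let $P^{(i)}$ be the mean of the operators $\pi_{x^{(i)},\eta^{(i)}}(u)$ over $u \in U^{(i)}$. Then $\tr P^{(i)}$ is independent of $i$.
\end{lemma}
\begin{proof}
We put $Q_m^{(i)}=I_{C^{(i)}}(m)^{\sigma}$. By $(*)$, for each large $m$ there are finitely many sections $u_n$ such that $U^{(i)}=\coprod_n u_n^{(i)} Q_m^{(i)}$. It follows that the mean over $U^{(i)}$ of a locally constant function on $\mathbf{U}$ is independent of $i$.

We fix such an $m$, and use the basis in the proof of Lemma \ref{Mackey}. Let $x_1=(C_1,\lambda_1) \in (X^{(i)})^{\sigma}$. The operator $P^{(i)}$ kills $\mathbf{e}_{x_1}$ if $\psi \circ \lambda_1$ is non-trivial on $I_{C_1}^+ \cap Q_m^{(i)}$. As in the proof of Lemma \ref{root}, this happens if some simple affine root $\alpha$ for $C_1$ satisfies $\alpha (o_{C^{(i)}}) \geq m$. The region of an apartment where all the simple affine roots are less than $m$ is bounded. So $P^{(i)} \mathbf{e}_{x_1} \neq 0$ only if the distance from $C_1$ to $C^{(i)}$ is below a bound independent of $i$.

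By Lemma \ref{family} and the Bruhat decomposition, the remaining $x_1$ are translates of $x^{(i)}$ by elements of a compact subset of $\mathbf{G}$. By $(*)$, this subset is covered by finitely many cosets $g_n (\mathbf{H}_l \cap \mathbf{G})$, where the $g_n$ are sections and the cosets are distinct at $\infty$. They are distinct at $i$, because $\mathbf{H}_l$ is closed. Therefore $\tr P^{(i)}$ is the mean over $U^{(i)}$ of the locally constant function $u \mapsto \sum_n \dot{\theta}(g_n^{-1} u g_n)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{mainthm} in characteristic $p$]
We take a compact open neighborhood $\mathbf{W}$ of $\gamma$ in $\mathbf{T}$. No root is trivial on $\gamma$, and no non-trivial element of the Weyl group fixes $\gamma$. So, for small $\mathbf{W}$, the elements of $W^{(i)}$ are strongly regular and pairwise not geometrically conjugate. We may also assume that $\Theta_{G,\eta}$ and $\Theta_{G',\eta}$ are constant on $W^{(\infty)}$. We put
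\[
 U^{(i)}=\bigl\{ usu^{-1} \bigm| u \in Q_1^{(i)},\ s \in W^{(i)} \bigr\}.
\]
These sets form a compact subset of $\mathbf{G}$. It is open, because the conjugation map $\cG \times \cT \to \cG$ is smooth over the regular elements of $\cT$. Let $P^{(i)}$ be as in Lemma \ref{trace}. For large finite $i$, that lemma and the Weyl integration formula give
\[
 \Theta_{G,\eta}(\gamma)=\tr P^{(\infty)}=\tr P^{(i)}
 =\frac{\int_{W^{(i)}} \delta (s) \Theta_{G^{(i)},\eta^{(i)}}(s)\, ds}{\int_{W^{(i)}} \delta (s)\, ds}.
\]
The same formula holds for $G'$, with the same $W^{(i)}$ and $\delta$. By \eqref{rank}, the number $\rk G^{(i)}-\rk G'^{(i)}$ is independent of $i$. Hence \eqref{main} over $K$ follows from \eqref{main} over $K^{(i)}$.
\end{proof}

\section{Minimality of packet}\label{Minimal}
We show that the sets $\Pi_{\eta}(G)$ have the minimality expected of $L$-packets. We call a function on the strongly regular elements of $G(K)$ stable if it is constant on stable conjugacy classes.

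\begin{proposition}
A linear combination of the characters of the members of $\Pi_{\eta}(G)$ is stable if and only if it is a multiple of $\Theta_{G,\eta}$.
\end{proposition}
\begin{proof}
The function $\Theta_{G,\eta}$ is stable by Theorem \ref{mainthm} with $G'=G$. Conversely, a stable function is invariant under $G_{\ad}(K)$, which is transitive on $\Pi_{\eta}(G)$. So it suffices to show that the characters of the members are linearly independent on the strongly regular elements.

Let $C$ be a $\sigma$-stable alcove. The members correspond to the $N_C^{\sigma}$-orbits in $X_C^{\sigma}$. Any $v \in V_C^{\sigma}$ with no zero component has a strongly regular lift $u \in (I_C^+)^{\sigma}$. By Lemma \ref{unique} and the proof of Lemma \ref{Mackey}, the character of a member at $u$ is the sum of $\psi (\lambda (v))$ over the pairs $(C,\lambda)$ in its orbit. Consider the matrix $\bigl( \psi (\lambda (v)) \bigr)$, indexed by all such $v$ and all $\sigma$-fixed generic pairs $(C,\lambda)$. It is the tensor product, over the $\sigma$-orbits in $\Delta$, of the matrices $\bigl( \psi (\Tr_{k_n/k}(yz)) \bigr)_{y,z \in k_n^{\times}}$, where $n$ is the length of the orbit. These are invertible, since Gauss sums are non-zero. This gives the linear independence.
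\end{proof}

\begin{corollary}
Assume that $Z$ is an induced torus, for example that $G$ is adjoint. Then every simple supercuspidal representation of $G(K)$ has a stable character. Matching the parameters gives a bijection $\pi \mapsto \pi'$ between the simple supercuspidal representations of $G(K)$ and $G'(K)$, and
\[
 \tr \pi (\gamma)=(-1)^{\rk G-\rk G'} \tr \pi' (\gamma')
\]
for any corresponding strongly regular elements $\gamma$ and $\gamma'$.
\end{corollary}
\begin{proof}
All the packets are singletons, so this follows from Proposition \ref{class} and Theorem \ref{mainthm}.
\end{proof}

\end{document}
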